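\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newenvironment{stat}[1]{\par\medskip\refstepcounter{equation}\noindent
{\bf(\theequation) #1.}\itshape}{\par\medskip}
\newcommand{\para}[1]{\par\medskip\refstepcounter{equation}\noindent
{\bf(\theequation) #1.}}
\newcommand{\pf}{\noindent{\em Proof.}\ }
\newcommand{\fp}{\hfill$\Box$\par\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pj}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\bY}{\mathbf Y}
\newcommand{\eu}{\mathrm e}
\newcommand{\eps}{\epsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Quot}{Quot}
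\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\LARGE\bf Conjecture $\cO$ for the moduli space\\[3pt]
of flat SU($n$) connections}
\bigskip\bigskip

\noindent
Fix a compact Riemann surface $\Sigma$ of genus $g\ge2$ and coprime
integers $n\ge2$ and $d$. The flat SU($n$) connections on the
complement of a point of $\Sigma$, with holonomy $e^{2\pi id/n}$ about
that point, form a Fano manifold $N$ of index 2. We will prove that the
largest eigenvalue of quantum multiplication by $c_1(N)$ is
$$\Lambda=4n(g-1)\cot\frac{\pi}{2n},$$
that it is simple, and that $-\Lambda$ is the only other eigenvalue of
the same modulus. This establishes Conjecture $\cO$ of Galkin, Golyshev
and Iritani \cite{ggi} for $N$, in every rank and genus. In fact the
whole spectrum lies in a regular $2n$-gon of radius $\Lambda$.

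The classical topology of $N$ is well understood. Its Betti numbers are
due to Harder--Narasimhan \cite{hn} and Atiyah--Bott \cite{ab}, and a
complete set of relations to Earl--Kirwan \cite{ek}. For SU(2),
Thaddeus \cite{th} recovered the Betti numbers from the symplectic
geometry of $N$ itself, and asked what survives for other groups. Our
subject is the basic symplectic invariant of $N$, its quantum
cohomology, where the gap between SU(2) and SU($n$) has been much wider.

For $n=2$ this ring was predicted in \cite{bjsv} and computed by
Mu\~noz \cite{mu}, and our theorem can be read off from his answer. In
higher rank the closest work is that of Daemi--Xie \cite{dx} and
Daemi--Iida--Scaduto \cite{dis}. They study the U(3) instanton homology
of $S^1\times\Sigma$, which is expected to be the same ring. They find
the part of its spectrum lying over three special values of the point
classes, and show that the extreme eigenvalues in that part are simple.
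Conjecture $\cO$ itself is known for homogeneous spaces \cite{cl} and
projective complete intersections \cite{ke}, among others, but it fails
for some toric manifolds \cite{ghi}.

The usual tool for proving it is the Perron--Frobenius theorem. We know
of no positivity which would make that theorem apply to $N$, and use
potential theory instead. Each eigenvalue is attached to a curve
$y\pm1/y=P(x)$, and is bounded by the values of a harmonic function at
the singular points of that curve. We then let $P$ vary freely, and
prove a maximum principle which forces the worst case to be a Chebyshev
polynomial. These curves are those of Seiberg--Witten theory \cite{sw},
where the special role of Chebyshev polynomials is familiar
\cite{ds,mm}. No physical argument is used below.

Section \ref{bkg} states the main theorem and recalls some facts about
sheaves on $\Sigma$. Sections \ref{kir} and \ref{curve} are
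preparatory. They pass from the quantum product to the curves just
mentioned, with full proofs, since we have no published source to quote.
Section \ref{ext} solves the extremal problem, and is the heart of the
paper. Section \ref{proof} deduces the main theorem, and
\S\ref{final} contains examples.

Cohomology has complex coefficients, and the Koszul sign rule is
understood.

\section{The moduli space of flat SU($n$) connections}\label{bkg}

By \cite{ns}, $N$ is the space of stable bundles of rank $n$ with a
fixed determinant of degree $d$. Its complex dimension is
$(n^2-1)(g-1)$, and $c_1(N)=2\Theta$, where $\Theta$ is the ample
generator of $H^2(N,\Z)$ \cite{ra}. Write $QH(N)$ for $H^*(N)$ with the
small quantum product $\star$, the quantum parameter being set to 1.

\begin{stat}{Main Theorem}\label{main}
Every eigenvalue of $c_1(N)\,\star$ on $QH(N)$ lies in the regular
polygon with vertices $\Lambda e^{\pi ij/n}$, $0\le j<2n$. The vertices
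$\Lambda$ and $-\Lambda$ are eigenvalues of algebraic multiplicity one.
The other vertices are not eigenvalues.
\end{stat}

For a Fano manifold of index $r$, Conjecture $\cO$ asserts that the
spectral radius of $c_1\star$ is a simple eigenvalue, and that any
eigenvalue of the same modulus differs from it by an $r$th root of
unity. Galkin \cite{ga} conjectured that the spectral radius exceeds
the dimension plus one, except for projective space.

\begin{stat}{Corollary}
Conjecture $\cO$ and Galkin's lower bound hold for $N$.
\end{stat}

\pf The first is immediate. For the second, $\cot(\pi/2n)\ge n/2$, so
$\Lambda\ge2n^2(g-1)$. \fp

Let $M$ be the space of all stable bundles of rank $n$ and degree $d$,
and $J$ the Jacobian of $\Sigma$. The covering $N\times J\to M$ is an
isomorphism on cohomology \cite{hn,ab}. Rational curves lift to it and
are constant in $J$, so
\begin{equation}\label{prod}
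QH(M)=QH(N)\otimes H^*(J).
\end{equation}

\para{The Hall product}
Let $\cC_\alpha$ be the stack of coherent sheaves on $\Sigma$ of class
$\alpha=(\mbox{rank},\mbox{degree})$. It is smooth and irreducible. Put
$\cH_\alpha=H^*(\cC_\alpha)$. The exact sequences
$0\to A\to E\to B\to0$, with $A,B$ of classes $\alpha,\beta$, form a
vector bundle stack over $\cC_\alpha\times\cC_\beta$. This stack is
proper over $\cC_{\alpha+\beta}$, of relative dimension $\chi(A,B)$.
Pushing forward $a(A)\,b(B)$ defines an associative product
$a*b\in\cH_{\alpha+\beta}$, as in \cite{ks}.

\begin{stat}{Theorem (Atiyah--Bott, Heinloth)}\label{abh}
Let $\alpha$ have positive rank. Then $\cH_\alpha$ is the free graded
commutative algebra on the K\"unneth components of positive degree of
all Chern classes of the universal sheaf $\cE$. Restriction to the
semistable locus is surjective. Its kernel is spanned by the products
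$a*b$ in which the first factor has slope greater than that of $\alpha$.
\end{stat}

See \cite{ab,he}. Torsion sheaves have slope $+\infty$. The last two
assertions express the perfection of the Harder--Narasimhan
stratification, whose Gysin maps are the leading terms of Hall products.

\section{The quantum Kirwan map}\label{kir}

Write $\cH=\cH_{n,d}$. Since $n$ and $d$ are coprime, some determinant
line bundle has weight one for the scalar automorphisms. It gives a
splitting $\cC_{n,d}=X\times B\Gm$, with $M$ open in $X$, and hence
$\cH=H^*(X)[u]$.

Let $I\subset\cH$ be the span of the graded commutators
$a*b\mp b*a$. It is an ideal, because on either stack of exact
sequences a class in $\cH$ agrees with its pullback under direct sum.

\begin{stat}{Proposition}\label{trace}
There is a ring isomorphism $\kappa:\cH/I\to QH(M)[u]$ which agrees
with restriction on classes of degree less than 4.
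\end{stat}

The map $\kappa$ is a version of Woodward's quantum Kirwan map
\cite{wo}. We construct it with quasimaps \cite{ckm}. Nesterov
\cite{nes} has treated quasimaps to moduli of sheaves on surfaces.

\para{Quasimaps}
The complement of $M$ in $X$ has codimension at least 2. So the sections
of a very ample power of the theta bundle extend to $X$. They vanish
off $M$, by the Hilbert--Mumford inequality for a destabilizing
subsheaf. This gives a map $X\to\Pj=[\C^{m+1}/\Gm]$ under which the
preimage of $\Pj^m$ is $M$, embedded as a closed subvariety.

A {\em quasimap} is a map from a marked nodal curve of genus 0 to $X$
(or $\Pj$) which lands in $M$ (or $\Pj^m$) except at finitely many smooth
unmarked {\em base points}. Quasimaps form derived stacks $\fQ(X)$ and
$\fQ(\Pj)$, and the latter is smooth over the stack of curves. A
quasimap to $X$ has $\Theta$-degree $\ge0$, and its $c_1(X)$-degree is
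twice this.

Suppose that a quasimap is given by a family $\cE$, and that
$0\to A\to\cE_b\to B\to0$ is exact at a smooth unmarked point $b$.
Following Langton \cite{la}, form the {\em modification}
$\cE'=\ker(\cE\to B)$. It is again a quasimap, with an exact sequence
\begin{equation}\label{flip}
0\to B\otimes T^*_b\to\cE'_b\to A\to0.
\end{equation}
Modifying $\cE'$ along this sequence gives $\cE(-b)$, which is the
original quasimap. By Riemann--Roch, the $\Theta$-degree of $\cE'$ is
less than that of $\cE$ by
$\delta(A)=n\deg A-d\,{\rm rk}\,A$.

\begin{stat}{Lemma}
The map $\pi:\fQ(X)\to\fQ(\Pj)$ is representable, quasi-smooth and
proper.
\end{stat}

\pf An automorphism of a flat family is determined by its generic
value, so $\pi$ is representable. The tangent complex of $X$ lies in
degrees $\le0$, so its hypercohomology on a curve lies in degrees
$\le1$. As $\fQ(\Pj)$ is smooth, $\pi$ is quasi-smooth.

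A quasimap of degree $\beta$ with a base point is a modification of one
of smaller degree, along a quotient $A$ with $0<\delta(A)\le\beta$.
Such $A$ lie in finitely many classes. Maps to $M$ of given degree are
bounded, and so are Quot schemes. By induction $\pi$ is of finite type.

Finally, take a quasimap to $\Pj$ over a discrete valuation ring, with
a lift to $X$ on the generic fiber. The lift extends uniquely over the
complement of the finite set $Z$ of base points in the special fiber,
since $M$ is closed in $\Pj^m$. The total space is regular at $Z$. Near
$Z\times\Sigma$ the family of sheaves is torsion-free, so its direct
image across $Z\times\Sigma$ is coherent. Two local parameters at a
point of $Z$ form a regular sequence on this direct image. It is
therefore flat, and it is the only flat extension. The identifications
of line bundles and sections extend by Hartogs' theorem. \fp

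So if a proper Deligne--Mumford stack $Q$ carries a family of quasimaps
to $\Pj$, its pullback $Q_X$ under $\pi$ is proper and has a virtual
class $\pi^![Q]$ \cite{ma,kh}. This construction respects proper
push-forward and rational equivalence. It also respects gluing at
nodes, since maps from a union of curves form a derived fiber product.

Let $Q^k_r$ be the space of stable $r$-pointed quasimaps to $\Pj$, of a
given degree, whose base points have length $<k$ and whose tails have
degree $\ge k$. A {\em tail} is a component with only one special point.
For $r\ge3$ this is a proper Deligne--Mumford stack, smooth over the
stack of curves. Contracting the tails of degree $k$ gives a birational
map $Q_r^k\to Q_r^{k+1}$ \cite{to,ckm}. For $k=1$ we have stable maps,
and so obtain the Gromov--Witten invariants of $M$. For large $k$ there
are no tails. The next lemma is an easy case of wall-crossing; compare
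\cite{zh}.

\begin{stat}{Lemma}\label{wall}
The three-point invariants of $M$ defined by $Q^k_3$ do not depend
on $k$.
\end{stat}

\pf Locally on $Q=Q_3^k$, let $z_1,z_2,\dots$ be the smoothing
parameters of the nodes which attach tails of degree $k$. Blow up
$Q\times\Pj^1$ in the ideal $\prod_i(z_i,t)$, which is globally defined.
Locally the result is given by equations $a_it=b_iz_i$ with
$[a_i:b_i]\in\Pj^1$. On it each ideal $(z_i,t)$ has a local generator
$f_i$.

The universal curve over $Q$ is the blow-up of the contracted curve in
ideals $(\zeta_i,z_i)$, where $\zeta_i$ is a fiber coordinate. The
sections defining the contracted quasimap lie in $(\zeta_i,z_i)^k$.
Blow up $(\zeta_i,f_i)$ instead, and divide the sections by the $k$th
power of the exceptional divisor. Some section has nonzero coefficient
of $\zeta_i^k$, so the new nodes are not base points. We obtain a family
of quasimaps.

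The fiber $t=1$ is $Q$ with the family pulled back from $Q_3^{k+1}$.
The fiber $t=0$ contains $Q$, with its own family, with multiplicity
one. On each of its other components $f_i=0$ for some $r>0$ values of
$i$, and $f_i=z_i$ for the rest. After a finite cover, the family there
is glued from $r$ tails and a family pulled back from $Q'=Q^k_{3+r}$.
So the virtual class of such a component comes from that of $Q'_X$ by
exterior products and Gysin maps.

Each tail has $c_1$-degree at least 2. Hence the virtual dimension of
$Q'_X$ is less than that of $Q_X$, by at least $2r-r$. The product of the
three insertions therefore already vanishes on the virtual class of
$Q'_X$, and these components contribute nothing. \fp

\noindent{\em Proof of \eqref{trace}.}
Let $Q_{r|l}$ be the space of quasimaps to $\Pj$ without tails, with $r$
marked points and $l$ {\em light} points. Light points are smooth and
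unmarked, but may meet each other and the base points. A component with
two special points is stable if it has positive degree or a light point.
These are proper Deligne--Mumford stacks, smooth over the stack of
curves \cite{ck}. A class $\tau\in H^*(X)$ can be inserted at a light
point. Summing over degrees, $Q_{2|1}$ then defines a bilinear form on
$H^*(M)$, hence an operator $\hat\tau$. Put $\kappa(\tau)=\hat\tau(1)$,
and extend linearly in $u$. By counting dimensions, $\kappa(\tau)$ is
the restriction of $\tau$ plus terms whose degrees are lower by
multiples of 4.

Consider the cross-ratio $Q_{2|2}\to\Pj^1$. In one fiber the light
points coincide, and in another a node separates them. Hence
$\widehat{\tau\tau'}=\hat\tau\hat\tau'$. The cross-ratio on $Q_{3|1}$,
together with \eqref{wall}, likewise gives
$\hat\tau(\alpha)\star\beta=\pm\alpha\star\hat\tau(\beta)$. Taking
$\alpha=1$ shows that $\hat\tau=\kappa(\tau)\star$. So $\kappa$ is a ring
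homomorphism.

By base change, inserting $a*b$ amounts to integrating $a(A)b(B)$ over
the derived stack of quasimaps with a sequence
$0\to A\to\cE_b\to B\to0$ at the light point. The component containing
that point has exactly two special points. So $T_b^*$ is canonically
trivial, and the component is stable whatever its degree. Modification
makes sense over any derived base, and by \eqref{flip} it maps this
stack to the one for $b*a$. It is an equivalence, because its square is
the identity. It preserves $A$, $B$, $u$ and the values at the marked
points. Hence $\kappa(I)=0$.

If $\delta(A)>0$, then the degree of $b*a$ is less than that of $a*b$,
by $4\delta(A)$. So by \eqref{abh} the associated graded ring of $\cH/I$,
for the filtration by degree, is a quotient of $H^*(M)[u]$. The map
induced on it by $\kappa$ is restriction. Therefore $\kappa$ is
bijective. \fp

\section{The spectral curve}\label{curve}

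We now make $I$ explicit. Write $\br{V,W}$ for $R{\rm Hom}$ along
$\Sigma$, and $K$ for the canonical bundle or its class. Let $\ell$ be the
universal line on $B\Gm$ and $x=c_1(\ell)$. Euler classes $\eu(\,\cdot\,)$
of complexes with nonzero weight are expanded in $1/x$, and $\Res$ takes
the coefficient of $1/x$.

Fix $p\in\Sigma$. Let $L$ be the universal line bundle of degree $k$,
parametrized by $J\times B\Gm$, with $L_p=\ell$. Put
$$\bY(x)=\eu(\cE^\vee\otimes\ell),\qquad Y=\bY|_p,\qquad
\Psi\,Y^{-k}=1/\eu\br{\cE,L}.$$
The coefficients of $\bY$ lie in $\cH\otimes H^*(\Sigma)$. Those of
$\Psi$ lie in $\cH\otimes H^*(J)$, and do not depend on $k$. Finally put
$$\eps=(-1)^n,\quad c=(-1)^{d+n(g-1)},\quad \bar Y=\eps/Y,\quad
w=Y-\bar Y,\quad \bar\Psi=c\,w^{2g-2}/\Psi.$$
Bars never denote complex conjugation.

\begin{stat}{Proposition}\label{rel}
The ideal $I$ is generated by the K\"unneth components of the
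coefficients of negative powers of $x$ in
$${\rm(a)}\ \ \bY(x+K)+\eps/\bY(x),\qquad\qquad
{\rm(b)}\ \ \Psi Y^{-k}+\bar\Psi\bar Y^{-k}\quad(k\in\Z).$$
\end{stat}

Here (a) is a form of Nekrasov's $qq$-character \cite{nek}, and (b)
deforms the Mumford relations. For $\phi\in\cH_\alpha$, write
$\Sub_\alpha\phi=\phi*1$ and $\Quot_\alpha\phi=1*\phi$ for its integrals
over the subsheaves and the quotients of $\cE$. Extend both operations
$\cH$-linearly. The proof needs three lemmas.

\begin{stat}{Lemma}\label{gen}
The ideal $I$ is generated by the classes
$\Sub_\alpha\phi-\Quot_\alpha\phi$, where either $\alpha=(0,1)$, or
$\alpha=(1,k)$ and $\phi$ is pulled back from $J\times B\Gm$ by the
determinant. The relations for $\alpha=(0,1)$ imply those for
$\alpha=(0,m)$.
\end{stat}

\pf Work modulo the stated relations, and call $a$ {\em central} if
$a*b\equiv\pm b*a$ for all $b$ of complementary class. A product of
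central elements is central. When $B$ has positive rank, every class
$a(A)b(B)$ is a sum of classes $\phi(A)\tau(E)$, by \eqref{abh}. Hence
$\cH_{0,1}$ is central, using only its own relations.

For fixed $\alpha$ and $\beta$, the products $a*b$ span an ideal of
$\cH_{\alpha+\beta}$. If the general sheaf has a subsheaf of class
$\alpha$, this ideal contains 1: integrate a power of a determinant line
bundle which is ample on the general fiber. So $\cH_{0,m}$ is spanned
by products from $\cH_{0,1}$, which proves the last assertion. Likewise
all classes of rank $\ge2$ are sums of products of classes of rank one.

It remains to show that $a*b\equiv\pm b*a$ when $a$ has rank one. We use
induction on $\deg a+\deg b$, and may assume as above that $b=1$. By
\eqref{abh}, $a$ is a pullback from $J\times B\Gm$ plus a sum of terms
$t*a'$ with $t\in\cH_{0,1}$. For these,
$$t*a'*1\equiv\pm\,a'*(1*t)\equiv\pm\,1*t*a'.$$
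The second step holds by induction, since
$\deg a'+\deg(1*t)=\deg a-2n$. \fp

\begin{stat}{Lemma}\label{sub}
Let $T$ denote the universal sheaf of length $m$, and let $L$ have
degree $k-m$. For $\phi\in\cH_{1,k}$,
$$\Sub_{1,k}\phi=-\sum_{m\ge0}\Sub_{0,m}\Res\int_J\phi(L\oplus T)\,
\frac{\eu\br{T,L}\;\eu\br{L,T}}{\eu\br{L,\cE}}.$$
\end{stat}

\pf The sum is finite, since the rank of $\br{L,\cE}$ grows with $m$. By
\eqref{abh} it suffices to check the identity on the families
$E=E_0\oplus T_1\oplus\dots\oplus T_r$, for all $r$. Here $E_0$ is the
universal vector bundle, and $T_j$ has length one, variable support
$p_j$, and weight $z_j$. We may discard classes of large degree on the
stack of bundles. Now apply torus localization \cite{gp}.

For $S\subset\{1,\dots,r\}$ put $A=L\oplus\bigoplus_{j\in S}T_j$ and
$$F_S=\phi(A)\big/\eu\bigl(\br{A,E-A}+\br{L,L}\bigr).$$
This is a rational function of $x$, with poles at $0$ and at the $z_j$.
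The fixed subsheaves of rank one are the $A$ with $L\subset E_0$. They
form the projectivization of $\br{L,E_0}$, with hyperplane class $-x$.
So the left side is minus the residue of $\sum_S\int_JF_S$ at $x=0$.
Localizing $\Sub_{0,m}$ shows that the right side is minus the sum of
all finite residues of the same function.

It remains to cancel the residues at $x=z_j$. Let $j\notin S$, and
compare $F_S(L)$ with $F_{S\cup j}(L')$, where $L'=L(-p_j)$. The first
has its pole from the line bundle $\br{L,T_j}$. The second has its pole
from $-\br{T_j,L'}$. By Serre duality and adjunction, these line bundles
are dual. Where they are trivial we have $T_j=L|_{p_j}$, so $L=L'+T_j$
in $K$-theory and all remaining factors agree. The two residues are
therefore opposite. \fp

\begin{stat}{Lemma}\label{pts}
On the space of quotients $\cE\to T$ of length $m$, the class
$\eu\br{L,T}/\eu\br{LK^{-1},T}$ pushes forward, under the map recording
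the support in $\Sigma^{(m)}$, to $\binom{2g-2}{m}Y^{-m}$ times the class
of a point.
\end{stat}

\pf Call the push-forward $\nu_m$, and let $m>0$. The quotients of
$\cE\oplus LK^{-1}$ of length $m$ have virtual dimension $mn>m$ over
$\Sigma^{(m)}$. So on that space $\eu\br{L,T}$ pushes forward to zero.

Localize with respect to the scaling of $L$. The fixed quotients are
$T_1\oplus T_2$, with $T_1$ a quotient of $\cE$ and
$T_2=LK^{-1}|_D$, $D\in\Sigma^{(j)}$. The bundle
$\br{L,T_2}=H^0(K^{-1}|_D)$ has Euler class $\binom{2-2g}{j}$ times a
point, so we may fix $D$. Then $\eu\br{\cE,T_2}=Y^j$, and
$\eu\br{T_1,T_2}\,\eu\br{T_2,T_1}=1$ by Serre duality. Hence
$$\sum_j\binom{2-2g}{j}Y^{-j}\,\nu_{m-j}=0,$$
where $\nu_{m-j}$ is pushed to $\Sigma^{(m)}$ by adding $D$. The result
follows by induction. \fp

\noindent{\em Proof of \eqref{rel}.}
The quotients and subsheaves of length one form the projectivizations
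of $\br{\cE,T}$ and $\br{T,\cE}=-\br{\cE,TK}^\vee$. So
$$\Quot_{0,1}\phi=\Res\int_\Sigma\phi/\bY(x),\qquad
\Sub_{0,1}\phi=-\eps\Res\int_\Sigma\phi\,\bY(x+K).$$
Their equality for all $\phi$ is (a).

Now let $\phi$ come from $J\times B\Gm$. A sheaf $A$ of rank one has a
natural nonzero map to $\det A$. Thus the stack of quotients $E\to A$
maps properly to the stack of nonzero maps $E\to L$, which is the
projectivization of $\br{\cE,L}$. In the latter, the maps with cokernel of
length $j$ have dimension $j(n-1)$ less than expected. So both stacks
have the expected dimension, and surjections onto line bundles are dense
in both. Hence
$$\Quot_{1,k}\phi=\Res\int_J\phi\,\Psi Y^{-k}.$$

Modulo (a), we may replace $\Sub_{0,m}$ by $\Quot_{0,m}$ in \eqref{sub}.
For $L$ of degree $k-m$, Serre duality gives
$$\eu\br{T,L}=(-1)^m/\eu\br{LK^{-1},T},\qquad
1/\eu\br{L,\cE}=c\,(\eps Y)^{k-m}Y^{2g-2}/\Psi.$$
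So by \eqref{pts},
$$\Sub_{1,k}\phi\equiv-\Res\int_J\phi\;
\frac{c\,(\eps Y)^kY^{2g-2}}{\Psi}\Bigl(1-\frac\eps{Y^2}\Bigr)^{2g-2}
=-\Res\int_J\phi\,\bar\Psi\bar Y^{-k}.$$
The equality of the two for all $\phi$ is (b). Now use \eqref{gen}. \fp

\para{Coordinates}\label{coord}
Let $\gamma_i$ be a basis of $H^1(\Sigma)$ and $\omega$ the class of a
point. Write $\log\bY=\log Y+\sum\gamma_iY_i+\omega Z$. Then
$Z=-d/x+\cdots$. The coefficients of positive degree in $Y$, $Y_i$ and
$Z$ freely generate $\cH$. Grothendieck--Riemann--Roch gives
\begin{equation}\label{grr}
\Psi=\psi\exp\Bigl(\theta\,Y'/Y+\sum\hat\gamma_iY_i\Bigr),\qquad
\psi'/\psi=(g-1)Y'/Y-Z.
\end{equation}
Here $\theta$ is the polarization of $J$, the $\hat\gamma_i$ are a basis
of $H^1(J)$, and
\begin{equation}\label{norm}
\psi=x^{d+n(g-1)}(1+s/x+\cdots),\qquad s=-c_1\br{\cE,\cO}.
\end{equation}
By \eqref{prod} and \eqref{trace}, $QH(N)$ is the quotient of $\cH/I$ by
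$c_1(\cE_p)$ and the classes of degree one. In it we have
$Y=x^n+O(x^{n-2})$ and $Y_i=O(x^{-2})$. Riemann--Roch also gives
$$c_1(N)=-c_1\br{\cE,\cE}=2ns.$$
So the eigenvalues we seek are the values of $2ns$ under the characters
$QH(N)\to\C$.

Let $\cP$ be the space of polynomials $P=x^n+O(x^{n-2})$. For $P\in\cP$,
let $S_P$ be the normalization of the affine curve
$$y+\eps/y=P(x).$$
Put $w=y-\eps/y$. Then $w^2=P^2-4\eps$, which is never a square. So $S_P$
is a connected double cover of the $x$-line. Denote its involution by a
bar. It has two points at infinity, and we call $\infty_+$ the one where
$y\sim x^n$.

\begin{stat}{Proposition}\label{char}
The characters of $QH(N)$ correspond bijectively to the pairs $(P,\psi)$,
where $P\in\cP$, and $\psi$ is a regular function on $S_P$ which has an
expansion of the form \eqref{norm} at $\infty_+$ and satisfies
$\psi\bar\psi=c\,w^{2g-2}$.
\end{stat}

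\pf A character kills the $Y_i$, so it is a pair of series $Y,\psi$.
Relation (a) says that $P=Y+\bar Y$ and $wZ+(2g-2)Y'$ are polynomials.
Given the first condition, we have $Y'/Y=P'/w$ and $2Y'=P'+w'$. The
second then says that
\begin{equation}\label{log}
w\,(\psi'/\psi-\bar\psi'/\bar\psi)\ \mbox{ is a polynomial.}
\end{equation}
By \eqref{grr}, relation (b) says that
$\psi(P'/w)^jY^{-k}+\bar\psi(-P'/w)^j\bar Y^{-k}$ is a polynomial for
$0\le j\le g$ and all $k$. Taking $j=0$ and $k=0,-1$ shows that $\psi$
and $\bar\psi$ are conjugate rational functions on $S_P$. Their sum and
product are polynomials, so they are regular.

For the converse, note that a function on $S_P$ has polynomial trace if
its only poles are simple ones at the branch points. The function
$P'/w=y^{-1}dy/dx$ is of this kind, and $\psi$ vanishes to order at least
$g-1$ at the branch points. So $\psi(P'/w)^jy^{-k}$ is of this kind for
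$j\le g$. So is $w\psi'/\psi$, because $\psi$ vanishes only where $w$
does. \fp

\para{The Chebyshev points}\label{cheb}
Suppose that $S_P$ has genus 0. It is then $\C^*$, and $y$ is a unit on
it. So in a suitable coordinate
$$x=t+\rho^2/t,\qquad y=t^n,\qquad\rho^{2n}=\eps.$$
We call these finitely many $P$ the {\em Chebyshev} polynomials. Note
that $i\rho$ runs over the $2n$th roots of unity. Put
$\zeta=e^{\pi i/n}$. The polynomial $w^2$ has $n-1$ double roots, and
the points $t=\rho\zeta^{\pm j}$ lie over the $j$th. Any $\psi$ as in
\eqref{char} has the form
$$\psi=w^{g-1}\,t^d\prod_{j=1}^{n-1}
\Bigl(\frac{t-\rho\zeta^j}{t-\rho\zeta^{-j}}\Bigr)^{k_j},
\qquad k_j\in\Z,\quad|k_j|\le g-1.$$
Substituting $\rho^2/t$ for $t$, we find that the norm condition and the
value of $s$ are
\begin{equation}\label{cond}
(-\rho^2)^d\,\zeta^{2\sum jk_j}=(-1)^{(n-1)(g-1)},\qquad
s=-2i\rho\sum_jk_j\sin\frac{\pi j}n.
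\end{equation}
Since $\sum_j\sin(\pi j/n)=\cot(\pi/2n)$, this is where $\Lambda$ comes
from. Curves of positive genus also occur in \eqref{char}, and no such
formula is available for them. Our task is to bound their eigenvalues.

\section{An extremal problem}\label{ext}

Fix $\lambda\in\C$ with $|\lambda|=1$. On $S_P$ consider the holomorphic
form
$$\mu=\frac\lambda n\,x\,\frac{dy}y.$$
It is odd under the involution, and equals $\lambda(1+O(x^{-2}))\,dx$ at
$\infty_+$. Let $\nu$ be the holomorphic form on the compactified curve
whose periods have the same real parts as those of $\mu$. Then
$$\re(\mu-\nu)=dH$$
for an odd harmonic function $H=H_P$ on $S_P$. It is the only odd
harmonic function for which $H-\re\lambda x$ is bounded near $\infty_+$.
Since $H$ is odd, it vanishes at the branch points, and $|H|$ is a
function of $x$. Define
$$f(P)=\frac12\sum_{w^2(x)=0}|H_P(x)|,$$
counting the $2n$ roots with multiplicity. For a Chebyshev polynomial,
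$H=\re\lambda(t-\rho^2/t)$, so
\begin{equation}\label{fcheb}
f(P)=2\,|\re(i\lambda\rho)|\cot(\pi/2n).
\end{equation}

\begin{stat}{Theorem}\label{max}
The function $f$ attains its maximum on $\cP$, and does so only at
Chebyshev polynomials.
\end{stat}

The function $f$ is far from continuous: it vanishes wherever $w^2$ has
distinct roots. We first show that a maximum exists, by a differential
inequality in the manner of Carleman. We then show that a maximum of
positive genus can be moved. For another maximum principle involving
forms with imaginary periods, see \cite{gk}.

\begin{stat}{Lemma}\label{usc}
The function $f$ is upper semicontinuous, and tends to 0 as $P$ tends to
infinity in $\cP$.
\end{stat}

\pf On the sheet $|y|\ge1$ write $\log y=\xi+i\eta$, and regard $\xi$ as
a function of $x$. Let $r_0$ be its largest value at a critical point of
$P$. The critical values of $P$ are the roots of a polynomial whose
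coefficients are weighted homogeneous functions on $\cP$, and these
vanish simultaneously only at $x^n$. So $r_0\to\infty$ as $P\to\infty$.

Let $r>0$ be a regular value of $\xi$. The set $\{\xi<r\}$ is the
preimage under $P$ of the interior of an ellipse. Each component $V$ is
a disc, and $\eta$ increases by $2\pi m_V$ around $\partial V$, where
$\sum m_V=n$. By Riemann--Hurwitz, there is one component if $r>r_0$ and
more than one if $r<r_0$.

On the part of $S_P$ over $V$, put $H_V=H-c_V\log|y|$, with $c_V$ chosen
so that $\oint_{\partial V}H_V\,d\eta=0$. Both $H_V$ and $\log|y|$ are odd
and harmonic. Green's formula on the double cover gives
$$\int_V\nabla H_V\cdot\nabla\log|y|=\oint_{\partial V}H_V\,d\eta
=r\oint_{\partial V}\partial_\xi H_V\,d\eta,$$
so all three vanish. It follows that $c_V$ minimizes the energy of
$H-c\log|y|$ over $V$. It also follows that $2\pi m_Vc_V$ is the flux of
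$H$ through $\partial V$. So $c_V$ is locally constant in $r$, and is zero
for $r>r_0$.

Let $D(r)=\sum_V\int_V|\nabla H_V|^2$. At regular values,
$$D=\sum_V\oint H_V\,\partial_\xi H_V\,d\eta,\qquad
D'=\sum_V\oint\bigl((\partial_\xi H_V)^2+(\partial_\eta H_V)^2\bigr)\,d\eta.$$
Wirtinger's inequality
$\oint H_V^2\le m_V^2\oint(\partial_\eta H_V)^2$ therefore gives
$$D'\ge2D/\max m_V.$$
At a critical value $D$ can only jump upward, by the minimizing property
of $c_V$. As $r\to\infty$ we have $H=\re\lambda y^{1/n}+O(1)$, so
$D\sim\pi e^{2r/n}$. Integrating downward from infinity, we get
$D(r)\le\pi e^{2r/n}$ for all $r$. If $r_0>2$, we also get
$$D(2)\le\pi\exp\Bigl(\frac{2r_0}n-\frac{2(r_0-2)}{n-1}\Bigr).$$
This tends to 0 as $r_0\to\infty$.

For any $R>0$ there is a regular value $r\in[R,R+1]$ with
$D'(r)\le D(R+1)$. Since $H_V$ has mean zero on $\partial V$, the maximum
principle gives, everywhere over $V$,
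$$|H_V|\le\oint|\partial_\eta H_V|\,d\eta\le\bigl(2\pi n\,D(R+1)\bigr)^{1/2}.$$
At the roots of $w^2$ we have $|y|=1$, so $H=H_V$ there. Taking $R=1$
shows that $f\to0$ at infinity.

Now let $P_j\to P$. Taking $R$ large shows that the $H_{P_j}$ are
uniformly bounded over each compact set in the $x$-line. By the maximum
principle, $H_{P_j}-\re\lambda x$ is uniformly bounded near $\infty_+$.
Any subsequential limit, away from the roots of $w^2$, is odd and
harmonic, and is bounded near those roots. So it extends to $S_P$ and
equals $H_P$. Draw a small circle about a root $x_0$ for $P$. The values
of $|H_{P_j}|$ at the roots inside it are at most the maximum of
$|H_{P_j}|$ on the circle. Letting $j\to\infty$ and then shrinking the
circle, we see that their upper limit is at most $|H_P(x_0)|$. \fp

\begin{stat}{Lemma}\label{disc}
Suppose that $f$ attains its maximum at $P_0$, and that $S_{P_0}$ has
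genus $h>0$. Then there is a nonconstant holomorphic disc in $\cP$,
centered at $P_0$, on which $f$ is constant.
\end{stat}

\pf Write $P_0^2-4\eps=R_0F_0^2$, with both factors monic and $R_0$
squarefree. Then $\deg R_0=2h+2$ and $\deg F_0=l=n-1-h$. Over each root
of $F_0$, counted with multiplicity, choose a point $p_j\in S_{P_0}$ with
$H(p_j)\ge0$.

Consider the tuples $u=(P,R,p_1,\dots,p_l)$, with $P\in\cP$, $R$ monic of
degree $2h+2$, and $p_j$ on the curve $z^2=R(x)$, such that
$$P^2-4\eps=RF^2,\qquad F=\prod_j(x-x(p_j)).$$
Let $U$ be an irreducible component of the germ of this space at the
given point $u_0$. There are $(n-1)+(2h+2)+l$ unknowns and $2n$
equations, so $\dim U\ge h$. The map $U\to\cP$ has finite fibers. The
curves $S_P=\{z^2=R\}$ form a smooth family over $U$. Put
$$\varphi(u)=\sum_jH_P(p_j).$$
Then $\varphi(u)\le f(P)\le f(P_0)=\varphi(u_0)$. So $\varphi$ has a
maximum at $u_0$, and it suffices to find a curve through $u_0$ on which
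$\varphi$ is constant.

Let $\gamma$ be half the sum of paths from $\bar p_j$ to $p_j$, so that
$\varphi=\int_\gamma dH$. Adding a real cycle to $\gamma$ does not change
this integral. We may therefore arrange that, at $u_0$, every holomorphic
form on the compact curve has integral zero over $\gamma$. Choose a
symplectic basis $A_i,B_i$ of cycles, with normalized holomorphic forms
$\omega_i$ and period matrix $\tau$. Define holomorphic functions on $U$
by
$$W=\int_\gamma\mu,\qquad v_i=\int_\gamma\omega_i,\qquad
a_i=\oint_{A_i}\mu,$$
subtracting constants from $W$ and the $a_i$ so that they vanish at
$u_0$, as the $v_i$ do. Write $\nu=\sum b_i\omega_i$. The $b_i$ are
continuous, and
\begin{equation}\label{phi}
\varphi-\varphi(u_0)=\re(W-b\cdot v).
\end{equation}

Restrict the family to a curve in $U$ with parameter $t$. On the total
space, $\mu$ is a 1-form. It vanishes along the sections $p_j$ and
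$\bar p_j$, because $y^2=\eps$ there. Moreover
$$d\mu=dt\wedge\sigma,\qquad
\sigma=-\frac\lambda n\,\frac{\dot P\,dx}{w}.$$
Differentiating $P^2-4\eps=RF^2$ shows that $F$ divides $\dot P$. The
quotient has degree at most $n-2-l=h-1$. So $\sigma$ is holomorphic on the
compact curve. By Stokes' theorem, the derivatives of $W$ and of the
periods of $\mu$ are the corresponding integrals of $\sigma$. Hence
$\sigma=\sum\dot a_i\omega_i$, and
\begin{equation}\label{special}
dW=v\cdot da,\qquad d\oint_B\mu=\tau\,da.
\end{equation}
If $a$ is constant on a curve, then $\sigma=0$, so $P$ is constant, which
is impossible. Thus $a:U\to\C^h$ is a finite map, and $\dim U=h$.

If $v$ vanishes on a curve through $u_0$, then so does $W$. By
\eqref{phi}, $\varphi$ is then constant on this curve and we are done.
Suppose instead that $u_0$ is an isolated zero of $v$. Then $v$ is a
finite map onto a neighborhood of $0\in\C^h$. We will derive a
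contradiction.

First suppose $b(u_0)\ne0$. Choose a curve through $u_0$ which $v$ maps
onto a line not annihilated by $b(u_0)$. Along it $W=o(|v|)$, by
\eqref{special}. So $W-b\cdot v=Ct^p+o(|t|^p)$ for some $C\ne0$ and
$p>0$. Its real part takes positive values, contradicting maximality.

So $b(u_0)=0$, which means that $\mu$ has imaginary periods at $u_0$.
Along any curve through $u_0$, \eqref{special} shows that the real parts
of its periods are $\re(a,\tau a)+o(|a|)$. By definition they equal
$\re(b,\tau b)$. Since ${\rm Im}\,\tau$ is invertible, $b=a+o(|a|)$. Hence
\begin{equation}\label{second}
\varphi-\varphi(u_0)=\re(W-a\cdot v)+o(|a|\,|v|).
\end{equation}
Blow up the origin in $\C^h$, take the finite cover induced by $a$, and
normalize. The function $W$ is not identically zero, since $v$ is not.
So at a general point of an exceptional divisor there are coordinates
$t,t_2,\dots,t_h$ in which
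$$a=t^q(1,t_2,\dots,t_h),\qquad W=C\,t^p,$$
with $C$ a unit. From $dW=v\cdot da$ we obtain
$$t^qv_i=\partial W/\partial t_i\quad(i\ge2),\qquad
q\;a\cdot v=t\;\partial W/\partial t.$$
Thus $v=O(t^{p-q})$, and $p>q$ because $v(u_0)=0$. Now fix
$t_2,\dots,t_h$. Then \eqref{second} becomes
$$\varphi-\varphi(u_0)=(1-p/q)\re(Ct^p)+o(|t|^p).$$
Again this takes positive values, a contradiction. \fp

\noindent{\em Proof of \eqref{max}.}
By \eqref{fcheb}, $f$ is positive somewhere. So by \eqref{usc} the set of
maxima is nonempty and compact. Suppose that it contains a polynomial
$P_0$ which is not Chebyshev. Choose a polynomial function $\Phi$ on
$\cP$ which vanishes at the Chebyshev points but not at $P_0$. Maximize
$|\Phi(P)|^2(1+\|P\|^2)$ over the set of maxima. The maximum occurs at a
point of positive genus, so \eqref{disc} gives a disc of maxima centered
there. This is impossible, since the logarithm of the function is
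strictly plurisubharmonic where $\Phi\ne0$. \fp

\section{Proof of the main theorem}\label{proof}

We first bound the eigenvalues, then examine the case of equality, and
last compute the multiplicity.

\begin{stat}{Lemma}\label{green}
For every character $(P,\psi)$ and every $\lambda$ of modulus one,
$\re\lambda s\le(g-1)f(P)$.
\end{stat}

\pf The function
$$G=\frac12\log|\psi/\bar\psi|-\frac dn\log|y|$$
is odd, and equals $\re(s/x)+O(|x|^{-2})$ near $\infty_+$. It is harmonic
except for singularities $k_p\log|z|$, where $z$ is a local coordinate
at $p$ and $k_p=\frac12(\ord_p\psi-\ord_p\bar\psi)$. Apply Green's formula
to $G$ and $H$. The two ends of $S_P$ contribute equally, so
$$2\pi\sum_pk_pH(p)
=2\lim_{r\to\infty}\oint_{|x|=r}(H\,\partial_rG-G\,\partial_rH)\,|dx|
=-4\pi\re\lambda s.$$
Now $k_p=0$ unless $p$ is one of the two points over a root of $w^2$ of
even multiplicity $m$. In that case $\ord_p\psi$ and $\ord_p\bar\psi$ are
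nonnegative, with sum $(g-1)m$. So $|k_p|\le(g-1)m/2$, and the lemma
follows. \fp

\para{The polygon and its vertices}
Combining \eqref{green}, \eqref{max} and \eqref{fcheb} gives
$$\re(\lambda\cdot2ns)\le\Lambda\max_j\re(\lambda e^{\pi ij/n})$$
for every $\lambda$. So every eigenvalue $2ns$ lies in the polygon.

Suppose that $2ns$ is a vertex, and choose $\lambda$ with $\lambda s>0$.
Then equality holds throughout, so $P$ is Chebyshev by \eqref{max}. By
\eqref{cond}, the $k_j$ all equal $g-1$ or all equal $1-g$. In either
case $\zeta^{2\sum jk_j}=(-1)^{(n-1)(g-1)}$. So the norm condition reads
$(-\rho^2)^d=1$. We also have $(-\rho^2)^n=1$. As $n$ and $d$ are coprime,
the condition holds exactly when $\rho^2=-1$.

Replacing $\rho$ by $-\rho$ only relabels the double roots. Hence exactly
two characters give vertices, and their eigenvalues are $\Lambda$ and
$-\Lambda$.

\para{The multiplicity}
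The algebra $QH(N)$ is a product of local algebras, one for each
character. We must show that the two just found are $\C$. Let $R$ be the
quotient of one of them by the square of its maximal ideal. By Nakayama's
lemma it suffices to show that $R=\C$.

Over $R$, relation (a) says that $P=Y+\bar Y$ and $P_i=wY_i$ are
polynomials, and that \eqref{log} holds. Write $P=P_0+\dot P$ and
$\psi=\psi_0+\dot\psi$, where $(P_0,\psi_0)$ is the character. By
\eqref{coord}, $\dot P$ and the $P_i$ have degree at most $n-2$, and $R$
is generated by the coefficients of $\dot P$, $P_i$ and $\dot\psi$.

Put $R'=R\otimes H^*(J)$. Relation (b) for $k=0,-1$ shows that $\Psi$ lies
in $R'[x,w,w^{-1}]$, where $w^2=P^2-4\eps$. This ring embeds in
$R'((1/x))$, so \eqref{grr} is an identity in it. We may therefore expand
that identity in Laurent series at any point.

Let $x_j$ be one of the $n-1$ double roots of $w_0^2$. Since
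$|k_j|=g-1$, the function $\psi_0$ is nonzero at one point over $x_j$ and
zero at the other. Expand at the first of these. The quadratic polynomial
with roots $\Psi$ and $\bar\Psi$ has coefficients in $R'[[x-x_j]]$, and has
distinct roots modulo the maximal ideal. By Hensel's lemma, $\Psi$ is a
unit of $R'[[x-x_j]]$, and so is $\psi$. Therefore
$$\log(\Psi/\psi)=\theta\,Y'/Y+\sum\hat\gamma_iP_i/w$$
has no pole at $x_j$. The first-order part of $Y'/Y$ is $(\dot P/w_0)'$.
It follows that $\dot P$ and the $P_i$ vanish at all $n-1$ points $x_j$.
So they are zero.

Now $\dot\psi/\psi_0$ is an odd rational function on $S_{P_0}$, and it
vanishes at infinity. It is regular at one point over each $x_j$, hence
at both. By \eqref{log} its differential is a polynomial times $dx/w_0$,
so it is regular everywhere else too. Hence $\dot\psi=0$ and $R=\C$.
This completes the proof of \eqref{main}. \fp

\section{Some final remarks}\label{final}

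The polygon in the main theorem has the right shape, as well as the right
radius.

\begin{stat}{Proposition}
For fixed $n$ and $d$, the convex hull of the spectrum of
$\Lambda^{-1}c_1(N)\,\star$ converges, as $g\to\infty$, to the polygon
whose vertices are the $2n$th roots of unity.
\end{stat}

\pf Fix any $\rho$ in \eqref{cheb}, and take $k_j=g-1$ for $j\ge2$. One of
the values $k_1=g-n,\dots,g-1$ satisfies \eqref{cond}, and it is allowed
when $g$ is large. Its eigenvalue differs from $-i\rho\Lambda$ by an
amount bounded independently of $g$. \fp

\para{Examples}
For $n=2$, formula \eqref{cond} gives the eigenvalues $8k$ for
$k\equiv g-1\pmod2$ and $8ik$ for $k\equiv g\pmod2$, where $|k|\le g-1$.
This agrees with \cite{mu}.

From rank three onward, \S\ref{ext} cannot be avoided. Take $n=3$, $d=1$
and $g=2$. Let $r=\pm i/3$ and $m=(x-r)(x+2r)$, and put $P=(x-r)m-6r$.
Then $w=(x-r)z$, where $z^2=m^2-12r(x+2r)$ is a curve of genus one. The
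function $\psi=z(m-2+z)/2$ satisfies \eqref{char}, with $s=2r$. So
$\pm4i$ are eigenvalues, while $\Lambda=12\sqrt3$.

\para{The Gamma conjecture}
By \cite{ggi}, Conjecture $\cO$ implies that the quantum differential
equation of $N$ has a distinguished line of solutions, those of smallest
growth along the positive real axis. Gamma Conjecture I predicts that
this line corresponds to the Gamma class of $N$. The main theorem supplies
the hypothesis needed to state that prediction in every rank. We have not
proved the prediction itself.

\end{document}
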